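# Optimal Static Dictionaries in Linear Time using Butterfly Retrieval

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *static dictionary* stores $n$ keys from a universe $[U]$, each with a value from $[\sigma]$. It needs at least $\mathrm{OPT}=\log\binom Un+n\log\sigma$ bits. Dictionaries with constant worst-case query time and $n^\varepsilon$ redundant bits were recently shown to exist for polynomial universes. Their construction involves large linear systems, and no linear-time algorithm was known. We present a dictionary that has a redundancy of $O(n^\varepsilon)$ words, constant worst-case query time and expected linear construction time, apart from a setup cost polynomial in the word size. It works for all $U$ and $\sigma$ and does not assume random hash functions. Without its hash function and its input-independent tables, the redundancy is a polylogarithmic number of words.

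The main tool is *butterfly retrieval*, a deterministic retrieval data structure without redundancy. It stores every gate of a fast Fourier transform and pays for the gates by hiding other data in them.

## 1 Introduction

A *static dictionary* represents a function $f:S\to[\sigma]$ on a set $S\subseteq[U]$ of $n$ keys, where $[k]=\{0,\dots,k-1\}$. A query for $x$ returns $f(x)$ if $x\in S$ and "None" otherwise. A *retrieval data structure* has the same interface but may answer arbitrarily for $x\notin S$. The information-theoretic lower bounds are
$$\mathrm{OPT}=\log\tbinom Un+n\log\sigma$$
bits for dictionaries and $n\log\sigma$ bits for retrieval. Space beyond the lower bound is called *redundancy*.

Dillinger, Hübschle-Schneider, Sanders and Walzer [5] close their work on ribbon retrieval by asking for small redundancy together with constant cost per element, also when values are long. For retrieval this goal has a limit. With values and words of $\Theta(\log n)$ bits, constant query time forces redundancy $\Omega(n)$ [12], which minimal perfect hashing attains [10]. For dictionaries, Hu, Liang, Yu, Zhang and Zhou [13] showed that constant query time is compatible with redundancy $n^\varepsilon$. Their theorem does not bound the construction time. We show that constant time per key suffices there as well.

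Let $w=\lceil\log(U\sigma)\rceil$. We work on a word RAM with word size $\Omega(w)$, multiplication and division. The construction may draw random bits. Everything a query needs is stored and counted.

Our starting point is *augmented retrieval* [13], in which a function is stored together with an unrelated array. We give a deterministic solution with a fast construction.

**Theorem 1 (Butterfly retrieval).** *Let $M=2^d\ge2$, let $q\equiv1\pmod M$ be a prime of $O(w)$ bits, and let a primitive $M$-th root of unity $\zeta\in\mathbb F_q$ be given. A function $f:J\to\mathbb F_q$ with $J\subseteq[M]$ and an array of $Md$ field elements can be stored together in exactly $|J|+Md$ field elements. Given $|J|$, retrieving a value of $f$ takes one probe. Reading an array entry takes at most three probes, one power of $\zeta$ and $O(1)$ field operations. The construction is deterministic and takes time $O(M\log^3M+w)$.*

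We combine this with an encoding of small buckets that sends only a small fraction of the data through Theorem 1. This gives our main result.

**Theorem 2.** *For every constant $\varepsilon>0$ and all $1\le n\le U$ and $\sigma\ge1$, there is a static dictionary with worst-case query time $O(1)$ and expected construction time $O(n+w^{O(1)})$. It occupies $\mathrm{OPT}+O(w\log^{10}(2n))$ bits, plus $O(wn^\varepsilon)$ bits for a hash function and for tables that do not depend on the input.*

For $U,\sigma\le n^{O(1)}$ this is $\mathrm{OPT}+O(n^\varepsilon)$ bits in total, built in expected time $O(n)$. Table 1 compares the result with earlier ones.

| | Year | $t_{\rm construct}$ | $t_{\rm query}$ | redundancy in bits |
|---|---|---|---|---|
| [7] | 1984 | $O(n)$ expected | $O(1)$ | $O(n\log n)$ |
| [17]† | 2001 | $O(n)$ expected | $O(1)$ | $o(n)$ |
| [18]† | 2008 | – | $O(1)$ | $n/\log^cn$ for any constant $c$ |
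| [22] | 2020 | – | $O(1)$ expected | $n^\varepsilon$ |
| [13] | 2025 | – | $O(1)$ | $n^\varepsilon$ |
| **Theorem 2** | | $O(n)$ expected | $O(1)$ | $n^\varepsilon$ |

**Table 1.** Static dictionaries for $U,\sigma\le n^{O(1)}$, with tables and hash functions counted. A dash means that the cited theorem states no bound. † For $\sigma=1$.

Theorem 2 also removes the restriction of [13] to polynomial $U$ and $\sigma$.

**Limitations.** The result is asymptotic, and its constants are far too large to compete with ribbon in practice. It does not improve retrieval of single bits or filters with a constant false positive rate.

**Outline.** Section 2 recalls the linear algebra behind retrieval. Section 3 describes our construction informally, and Section 4 discusses related work. The proofs follow. We analyze butterfly retrieval (Section 5), changes of base (Section 6), the concatenation of records of variable length (Section 7) and the dictionary (Section 8).

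## 2 Linear Algebra Based Retrieval and Augmentation

Most succinct retrieval data structures [3, 4, 5, 20] store a vector $Z$ over a finite field. They assign a row vector $\vec h(i)$ to each possible key and answer a query with $\vec h(i)\cdot Z$. Construction means solving the system $(\vec h(i)\cdot Z=f(i))_{i\in J}$. Small redundancy needs a system that is solvable when it is almost square. Fast queries need sparse rows. Fast construction needs structure that a solver can exploit.

Over a large field, Vandermonde rows meet the first and third requirements. The vector $Z$ then lists the coefficients of a polynomial of degree less than $|J|$, which can be found by fast interpolation. However, a query has to read all of $Z$.

In augmented retrieval an additional array, the *catalyst*, has to be stored anyway. Hu et al. [13] start from random rows with $O(\log n)$ nonzero entries and distribute the entries of each row over the equations of $O(\log n)$ catalyst cells. Applied to Vandermonde rows, this would need a catalyst of quadratic size.

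## 3 Butterfly Retrieval and Butterfly Dictionaries

**Hiding data in gates.** Suppose all answers can be computed from $Z$ by a linear circuit. Storing the value of every gate makes queries trivial, but wastes one cell per gate because a gate is determined by its two predecessors. We therefore add one catalyst element to each gate. It can be read back from the gate and its predecessors, so the cell is no longer wasted.

These offsets propagate and shift each output by a known amount, which we subtract before solving for $Z$. The catalyst needs only as many cells as the circuit has gates, however dense the matrix is. For Vandermonde rows at roots of unity, the circuit is the butterfly network of the fast Fourier transform.

**Buckets.** We permute the universe and cut it into buckets of about $\log^{10}n$ keys. Each bucket is encoded as one integer, with an inverse polynomial loss, such that a query reads $O(1)$ words of that integer.

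**Concatenation.** The lengths of these integers vary by up to about $\log^6n$ words. We cannot afford pointers to them, and prefix sums of the lengths face a cell-probe lower bound [19]. Instead we write each integer as a sequence of digits. Digits that every bucket has are stored in ordinary arrays or serve as catalyst. A digit that only some buckets have is stored by butterfly retrieval, with the bucket number as key.

**Analysis outline.** There are $O(\log^6n)$ retrieval instances of size $O(n/\log^{10}n)$, so Theorem 1 builds all of them in time $o(n)$, apart from the setup cost. The rest of the work is to make hashing, bucket encoding and changes of base run in linear time without losing space.

## 4 Related Results and Techniques

**Succinct dictionaries.** The first constant-time dictionary with $(1+o(1))\mathrm{OPT}$ bits is due to Brodnik and Munro [2]. Table 1 lists later improvements. Our overall architecture is that of Hu et al. [13]: buckets of polylogarithmic size, augmented retrieval for their variable parts, and a separate prime field for each bucket load. Their row sparsification can be viewed as our construction for a circuit that sums each row separately. The new step is to use a circuit with shared gates, which permits a dense matrix with a fast solver. Augmented retrieval with smaller catalysts is studied in [12].

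**Fractional bits.** Section 6 builds on Pătraşcu's spillover representation [18], the local base conversion of Dodis, Pătraşcu and Thorup [6], and Yu's operations on strings of fractional length [22]. The constant-depth tree of counts in Section 8.2 is from [18], and Yu gives a nearly lossless dictionary for polylogarithmically many keys. We need linear encoding time, so we prove our own versions. Our bucket code is simpler than Yu's because it only has to handle well-hashed sets.

**Hashing.** Splitting the universe by shifts and then permuting the pieces follows Arbitman, Naor and Segev [1]. The permutations are Luby–Rackoff networks [16], amplified by composition as in [15].

## 5 Analysis of Butterfly Retrieval

*Proof of Theorem 1.* The data structure has layers $Z_0,\dots,Z_d$ of $M$ cells each. The cells of layer $j$ are indexed by $(\alpha,\beta)\in[2^j]\times[2^{d-j}]$. Index the given array in the same way, as $x_j(\alpha,\beta)$ for $1\le j\le d$. Let $\zeta_j=\zeta^{2^{d-j}}$.

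For a polynomial $a(X)=\sum_{\beta<M}a_\beta X^\beta$, put $Z_0(0,\beta)=a_\beta$. For $j\ge1$ and $\alpha'=\alpha\bmod2^{j-1}$, put
$$Z_j(\alpha,\beta)=Z_{j-1}(\alpha',\beta)+\zeta_j^{\alpha}\,Z_{j-1}(\alpha',\beta+2^{d-j})+x_j(\alpha,\beta).\tag{1}$$

If $x=0$, then
$$Z_j(\alpha,\beta)=\sum_{i<2^j}a_{\beta+i2^{d-j}}\,\zeta_j^{\alpha i}.$$
This follows by induction on $j$, separating even from odd $i$ and using $\zeta_j^2=\zeta_{j-1}$. In particular $Z_d(\alpha,0)=a(\zeta^\alpha)$. Since (1) is linear in $(a,x)$, for general $x$ we have
$$Z_d(\alpha,0)=a(\zeta^\alpha)+c_\alpha,$$
where $c_\alpha$ does not depend on $a$.

The construction has three steps.

1. Evaluate (1) with $a=0$ to obtain all $c_\alpha$.
2. Find the polynomial $a$ of degree less than $|J|$ with $a(\zeta^\alpha)=f(\alpha)-c_\alpha$ for all $\alpha\in J$. It exists because the points $\zeta^\alpha$ are distinct.
3. Evaluate (1) with this $a$. Store layers $1,\dots,d$ and the first $|J|$ cells of layer $0$. The other cells of layer $0$ are zero.

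Now $f(\alpha)=Z_d(\alpha,0)$ for $\alpha\in J$, and (1) yields any entry of $x$ from three cells.

Steps 1 and 3 take time $O(Md)$. Fast interpolation takes $O(M\log^3M)$ ring operations and $|J|$ inversions [9, Chapter 10]. Prefix products reduce these inversions to a single one, which takes time $O(w)$. ∎

## 6 Local Changes of Base

From now on $n$ is sufficiently large and $\delta>0$ is a small constant. We set
$$A=2^{\lceil\delta\log n\rceil},\qquad T=2^{\lceil10\log n\rceil},\qquad\eta=n^{-2}.$$
Note that $T\le2^{10w}$.

By *tables* we mean input-independent data of $n^{O(\delta)}$ words that can be computed in expected time $n^{O(\delta)}w^{O(1)}$. The constants in these exponents are absolute. All other hidden constants may depend on $\delta$. Predecessor search among $g$ fixed integers below $n^{O(1)}$ takes constant time with a table of $O(gA)$ words, using a trie of degree $A$ and constant depth.

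Long integers are written in binary. A *read* returns $O(w)$ consecutive bits of one. An injection between tuples of integers is *local* if, given tables, it has two properties.

- A read of a component of the input can be answered in constant time by $O(1)$ reads of the output.
- The output can be computed in time linear in the number of words of input and output, where each component counts as at least one word.

A composition of constantly many local injections is local.

**Lemma 3.** *Let $g\le A$ and let $N,N_1,\dots,N_g$ be positive integers. The following local injections exist, each with a table of $O(gA)$ words.*

**(a)** *Union: $\{(j,z):z\in[N_j]\}\to[N']$ for some $N'\le(1+g/T)\sum_jN_j$.*

**(b)** *Product: $\prod_j[N_j]\to[N']$ for some $N'\le(1+4g/T)\prod_jN_j$.*

**(c)** *Splitting: $[N]\to\prod_{j=0}^g[Q_j]$, for any integers $Q_j\le2^{O(w)}$ with $Q_0\ge2T^2$, $Q_1,\dots,Q_g\ge2^{30w}$ and $\prod_{j=0}^gQ_j\ge(1+\eta)N$.*

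*Proof.* **(a)** Let $\Sigma=\sum_jN_j$. Let $2^e$ be the largest power of two not exceeding $\max(1,\Sigma/T)$, and let $K_j=\lceil N_j/2^e\rceil$. Map $(j,z)$ to $z+2^e\sum_{i<j}K_i$. The range has size at most $\Sigma+g(2^e-1)\le(1+g/T)\Sigma$. The low $e$ bits are unchanged. The remaining bits form a number below $2T+g$, and one predecessor search on it recovers $j$ and the high bits of $z$.

For (b) and (c) we use a *carry step*. Let $C,Q,K$ be integers with $a:=\lfloor Q/C\rfloor\ge T$ and $K\ge Ta$, and put $C'=\lceil K/a\rceil$. The step maps a carry $c\in[C]$ and an input digit $x\in[K]$ to an output digit and a new carry,
$$y=c+C\cdot(x\bmod a)\in[Q],\qquad c'=\lfloor x/a\rfloor\in[C'].$$
Then $c=y\bmod C$ and $x=\lfloor y/C\rfloor+ac'$. Moreover,
$$QC'\le C(a+1)(K/a+1)\le(1+1/T)^2\,CK.\tag{2}$$
We chain such steps, starting with $C=1$. Each input digit is then determined by two consecutive output digits, or by the last output digit and the final carry.

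**(b)** From component $j$, strip the low $e_j$ bits, where $2^{e_j}$ is the largest power of two not exceeding $\max(1,N_j/T)$. What remains is a digit of radix $K_j=\lceil N_j/2^{e_j}\rceil\le2T$, and $K_j2^{e_j}\le(1+1/T)N_j$.

Greedily merge consecutive digits into mixed-radix numbers with a range $K\in[2T^2,4T^3)$. This leaves a remainder with range below $2T^2$. Feed the merged digits into carry steps, choosing for $Q$ the power of two in $[TC,2TC)$. Then $T\le a<2T$, so $K\ge Ta$ and $C'\le4T^2$.

The output is the concatenation of the stripped bits and the output digits. It is preceded by one number of $O(\log n)$ bits that combines the final carry with the remainder. By (2), its range is at most $(1+1/T)^{3g}\prod_jN_j\le(1+4g/T)\prod_jN_j$.

**(c)** Perform carry steps with $Q=Q_1,\dots,Q_g$. In each step let $K$ be the power of two in $[Ta,2Ta)$, and let the input digit consist of the lowest $\log K$ unused bits of the input $z$. Inductively $C\le2T$, so $a\ge T$. Each step consumes $\Theta(w)$ bits, so a read of $z$ involves $O(1)$ steps.

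Suppose $E$ bits are consumed in total and the final carry has range $C_g$. By (2), the pair formed by this carry and $\lfloor z/2^E\rfloor$ has range at most
$$C_g\Big(\frac N{2^E}+1\Big)\le\frac{(1+1/T)^{2g}N}{Q_1\cdots Q_g}+2T\le Q_0\Big(\frac{(1+1/T)^{2g}}{1+\eta}+\frac1T\Big)\le Q_0.$$
This pair is the digit in $[Q_0]$. ∎

**Lemma 4.** *An array of $K\le n^2$ digits from $[Q]$, where $Q\le2^{O(w)}$, can be stored in $K\log Q+O(w\log n)$ bits with constant access time. The construction takes time $O(K+\log n)$, given tables that do not depend on $K$.*

*Proof.* Cut the array into blocks whose lengths are the powers of two in the binary expansion of $K$, longest first. Store $K$ and the addresses of the blocks. The block containing index $i$ is given by the highest bit in which $i$ and $K$ differ, which we find by table lookups.

Encode each block by applying Lemma 3(b) along a tree of constant depth. All nodes on one level have the same degree, a power of two that is at most $A$. The range grows by a factor of at most $(1+4A/T)^{n^2}\le2$, so a block loses at most two bits. The ranges produced by Lemma 3(b) have the form $K'2^e$ with $K'\le n^{O(1)}$, so the tables can be computed without expanding long numbers. ∎

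## 7 Concatenating Records of Variable Length

We need fields of almost prescribed size that contain the roots of unity required by Theorem 1. The following fact is a special case of the prime number theorem for short intervals in progressions with a powerful modulus. It goes back to Gallagher [8] and Iwaniec [14]; see [21, Section 3].

**Fact 5.** *Let $x$ be sufficiently large and let $R$ be the power of two in $(x^{1/10}/2,\,x^{1/10}]$. Then $(x,\,x+x^{9/10}]$ contains $\Omega(x^{9/10}/(R\log x))$ primes congruent to $1$ modulo $R$.*

Let $2^{30w}\le x\le2^{O(w)}$ and let $M\le2n$ be a power of two. Then $M$ divides $R$, so there is a prime $q\in(x,(1+\eta)x]$ with $q\equiv1\pmod M$. We call it a *Fourier prime near $x$*. Random sampling and primality testing find one in expected time $w^{O(1)}$.

Raising a quadratic non-residue to the power $(q-1)/M$ gives a primitive $M$-th root of unity $\zeta$. Any power $\zeta^e$ with $e<M$ is a product of $O(1/\delta)$ table entries, one for each base-$A$ digit of $e$. The queries of Theorem 1 therefore take constant time.

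**Theorem 6.** *Consider at most $\tau$ types $s$, with ranges $N_s$ and positive rational probabilities $p_s$ that sum to $1$, all described by $w^{O(1)}$ bits. Suppose that for some $\ell\le w\log^{O(1)}n$,*
$$\ell\le\log N_s\le\ell+O(\tau w)\ \text{ for all }s,\qquad\tau w\log n=o(\ell).$$
*Let $2\le m\le n$. Given tables, any $m$ records $(s_i,z_i)$ with $z_i\in[N_{s_i}]$ can be stored in*
$$\sum_i\log\frac{N_{s_i}}{p_{s_i}}+O(\tau w\log n)$$
*bits, such that obtaining $s_i$ and reading from $z_i$ take constant time. The construction is deterministic and takes time $O(m\ell/w+\tau(m\log^3n+w))$.*

*Proof.* Let $M=2^d\in[m,2m)$. We split each $z_i$ into four kinds of digits, whose radices depend only on the type.

**The header digit** has radix $I_s=\lceil p_sT^3\rceil+2T^2\le2T^3$. With $I=\sum_sI_s\le(1+\eta)T^3$, we have
$$I/I_s\le(1+\eta)/p_s.\tag{3}$$

**Variable digits** absorb the differences between the types. Let $W_s=N_s/I_s$ and $W=\min_sW_s$. Let $q$ be a Fourier prime near $2^{30w}$, and put $v_s=\lfloor\log_q(W_s/W)\rfloor$. Then $v:=\max_sv_s=O(\tau)$. Let $q_s$ be a Fourier prime near $q^{1-v_s}W_s/W$, a number in $[q,q^2)$.

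A record of type $s$ has $v_s$ variable digits of radix $q$ and one of radix $q_s$. These satisfy
$$qW_s/W\le q^{v_s}q_s\le(1+\eta)\,qW_s/W.\tag{4}$$
We provide $v$ *channels* over $\mathbb F_q$, and one channel over $\mathbb F_{q_s}$ for each type $s$. A record of type $s$ is *active* in the first $v_s$ channels over $\mathbb F_q$ and in the channel of its type. It has one variable digit for each channel in which it is active.

**Catalyst digits.** Every record has $2d$ catalyst digits for each channel, whether it is active there or not. They lie in the field of that channel. The product $P$ of their radices is the same for all types, and $\log P=O(\tau w\log n)=o(\ell)$.

**Plain digits** hold the rest. Since $W\ge2^\ell/(2T^3)$, we can write
$$\frac{(1+\eta)W}{qP}=q^ax$$
with an integer $0\le a=O(\ell/w)$ and $x\in[q,q^2)$. Every record has $a$ plain digits of radix $q$ and one of radix $q_*=\lceil x\rceil\le(1+\eta)x$.

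By (4), the product of all radices of a record of type $s$ satisfies
$$(1+\eta)N_s\le I_s\cdot q^{v_s}q_s\cdot P\cdot q^aq_*\le(1+\eta)^3N_s.\tag{5}$$
There are $O(\ell/w)$ digits, so Lemma 3(c) with $Q_0=I_s$ splits $z_i$ locally into these digits.

**Storage.** Partition $[I]$ into intervals of lengths $I_s$. The type and header digit of a record then form one element of $[I]$. These elements form one array. The plain digits of radix $q$ form a second array, and those of radix $q_*$ a third.

For each channel, let $J\subseteq[m]$ be the set of active records. Apply Theorem 1 to the function that maps $i\in J$ to its variable digit. As the array of Theorem 1, use the first $Md$ of the channel's $2dm$ catalyst digits, and append the other catalyst digits unchanged. The result has exactly as many cells as there are variable and catalyst digits belonging to the channel.

Store these $O(\tau)$ arrays by Lemma 4, together with their addresses and the numbers $|J|$. By (3) and (5), record $i$ accounts for at most $\log((1+\eta)^4N_{s_i}/p_{s_i})$ bits. As $m\eta\le1$, the space bound follows.

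**Running times.** A query reads entry $i$ of the first array and finds $s_i$ by predecessor search. It then knows in which channels record $i$ is active, so it never retrieves a key outside $J$. Every digit is available in constant time, and a read of $z_i$ needs $O(1)$ digits.

Splitting the records and writing the arrays take time $O(m\ell/w)$. Each of the $O(\tau)$ channels takes time $O(m\log^3n+w)$. ∎

## 8 Analysis of the Dictionary

If $n$ is below a constant depending on $\varepsilon$, we store a list. If $\sigma=1$ and $U<2n$, we store the complement of $S$, which can be computed in time $O(n)$ and has fewer than $U/2$ elements. We may therefore assume that $n$ is large and that
$$\lambda:=\log(U\sigma/n)\ge1.$$

We use the following parameters.

- A *cell* consists of $Y=2^t$ consecutive positions of the universe, where $U/(2n)<Y\le U/n$.
- $F$ is the power of two in $(\frac12\sqrt{\log n},\sqrt{\log n}\,]$. A *bucket* consists of $B=F^{20}=\Theta(\log^{10}n)$ cells, that is, of $u=BY$ positions.
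- $U'$ is the smallest multiple of $u$ that exceeds $U$. We regard $S$ as a subset of $[U']$, which has $m=U'/u$ buckets.
- The density is $\theta=n/U'$, so $\frac13\le\theta Y\le1$. There are at most $3n$ cells, the mean bucket load is $\mu=\theta u=\Theta(B)$, and $m=\Theta(n/B)$.
- The tolerance for bucket loads is $\Delta=\sqrt B\log n=\Theta(\log^6n)$.

Identify a cell with $\{0,1\}^t$. A prefix is *crowded* if at least two keys of the cell extend it. The *stem* of a key is its shortest prefix that is not crowded. Let $D$ be the total length of the stems in the cell. Equivalently, $D$ is the sum, over all crowded prefixes, of the number of keys extending them.

A cell is *tame* if it has at most $L=\lceil6\log n\rceil$ crowded prefixes. A set of $n$ keys is *well spread* if it has three properties:

- **(W1)** Every bucket has between $\mu-\Delta$ and $\mu+\Delta$ keys.
- **(W2)** Every cell is tame.
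- **(W3)** The sum of $D$ over all cells is at most $300n$.

These properties can be tested in time $O(n)$. Distribute the keys to cells by counting sort, then split the keys of each crowded prefix by their next bit, and stop if (W3) is violated.

### 8.1 Spreading the Keys

**Lemma 7.** *Let $k=2A^2$ and let $V\le2^{O(w)}$ be a power of two. There is a random permutation $\varphi$ of $[V]$ with constant evaluation time and the size and setup time of a table, such that the following holds. For any $j\le k$ distinct points, the tuple of their images is within total variation distance $n^{-3}$ of a uniform tuple of $j$ distinct points.*

*Proof.* If $V\le k^6$, store a uniformly random permutation. Otherwise write a point as a pair $(l,r)$ of bit strings, each with at least $k^3/2$ possible values, and apply
$$l\leftarrow l\oplus g_1(r),\qquad r\leftarrow r\oplus g_2(l),\qquad l\leftarrow l\oplus g_3(r).$$
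Each $g_i$ is an independent universal hash function into $[k^3]$, followed by a lookup in a uniformly random table. Except with probability $O(1/k)$, the hash function is injective on the at most $k$ distinct arguments it receives. In that case $g_i$ takes independent uniform values on them.

After the first round, the left halves are distinct except with probability $O(1/k)$. The second round then makes the right halves independent and uniform, and thus distinct except with probability $O(1/k)$. The third round then makes the left halves independent and uniform as well. So, for every starting tuple, the result is within distance $\gamma=O(1/k)$ of a uniform tuple of distinct points.

Independent repetitions form a Markov chain on tuples of distinct points, and its stationary distribution is uniform. After $i$ repetitions the distance is at most $(2\gamma)^i$. Thus $i=O(1/\delta)$ repetitions suffice. ∎

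**Lemma 8.** *There is a random permutation $\pi$ of $[U']$ with constant evaluation time and the size and setup time of a table, such that for every set $S$ of $n$ keys, $\pi(S)$ is well spread with probability at least $1/2$.*

*Proof.* Let $V_0=AY$ and $V=A^2Y$. The permutation has three stages.

**Stage 1.** Write $x=gV_0+y$ with $y\in[V_0]$ and $g\in[G_y]$, where $G_y=\lceil(U'-y)/V_0\rceil$. Replace $g$ by $(g+h(y))\bmod G_y$. Here $h$ is a random polynomial of degree less than $c$ over a prime field of order $\Theta(n^2U')$, and $c\ge8/\delta$ is an even constant.

Let $n_y$ be the number of keys with remainder $y$. The number of keys that receive a given quotient $g$ is a sum of $c$-wise independent indicators, one for each $y$ with $g<G_y$. Their means are $(1\pm O(n^{-2}))\,n_y/G_y$. Since $G_y=U'/V_0\pm1$ and $U'/V_0\ge n/A$, the sum has mean $\theta V_0\pm1$. The exception is an incomplete last interval, whose mean may be smaller.

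The $c$-th central moment of the sum is $O(A^{c/2})$. Hence it deviates from its mean by more than $A^{3/4}$ with probability $O(A^{-c/4})=O(n^{-2})$. With probability $1-o(1)$ no such deviation occurs for any $g$. In that case,
$$\text{every interval }H\text{ with }|H|\le V\text{ contains }\theta|H|\pm O(A^{7/4})\text{ keys.}\tag{6}$$
Fix an outcome of Stage 1 that satisfies (6).

**Stages 2 and 3.** Apply one permutation $\varphi$ from Lemma 7 within each of the $\lfloor U'/V\rfloor$ complete aligned intervals of length $V$. Then apply an independent copy to the last $V$ positions of $[U']$. We call all of these intervals *windows*. Each is a union of buckets.

When it is permuted, a window of Stage 2 holds $\theta V\pm O(A^{7/4})$ keys by (6). The same holds for the last window with probability $1-o(1)$. Indeed, (6) applies to its part that Stage 2 did not touch. The number of keys in its other part is within distance $n^{-3}$ of a hypergeometric variable, which obeys the Chernoff bounds [11].

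All of these loads are at most $2A^2$. By Lemma 7, we may therefore treat the content of any single window, right after it is permuted, as a uniformly random subset of density $\theta'=(1\pm O(A^{-1/4}))\theta$. This costs an error of $n^{-3}$ per window. The final content of each bucket arises in this way from some window.

**Property (W1).** A bucket load is hypergeometric with mean $\mu\pm1$. It violates (W1) with probability $\exp(-\Omega(\Delta^2/B))=n^{-\omega(1)}$.

**Property (W2).** Any $j$ given positions are all keys with probability at most $\theta'^j$, and $\theta'Y\le2$. Consider a set $\mathcal A$ of prefixes in a cell, none of which extends another. By a union bound over one pair of positions below each prefix, they are all crowded with probability at most $\prod_{v\in\mathcal A}2\cdot4^{-|v|}$.

The number $X$ of crowded prefixes is at most $\sum_v(|v|+1)$, where the sum is over the maximal crowded prefixes. These form such a set $\mathcal A$. Therefore
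$$\mathbb E\big[(3/2)^X\big]\le\sum_{\mathcal A}\prod_{v\in\mathcal A}3\,(3/8)^{|v|}\le\exp\Big(3\sum_{i\ge0}(3/4)^i\Big)=e^{12}.$$
So $\Pr[X>L]=O(n^{-3})$, and a union bound over the cells applies.

**Property (W3).** The value $D$ is at most the sum, over all prefixes, of the number of ordered pairs of distinct keys extending the prefix. Thus $\mathbb E[D]\le\sum_i2^i\cdot4\cdot4^{-i}=8$.

The tame cells of a window contribute at most $2A^2L$ in total, so the error $n^{-3}$ changes their expected contribution negligibly. Restricted to the event that the last window has the load stated above, the expected sum of $D$ over all tame cells is therefore at most $25n$. By Markov's inequality, it exceeds $300n$ with probability at most $1/12$.

The total failure probability is at most $1/12+o(1)$. ∎

### 8.2 Encoding a Bucket

A *code of range $N$* for a family of sets is an injection of the family into $[N]$. It is *searchable* if, given tables, constant time and $O(1)$ reads of a codeword suffice for two tasks. The first is to decide whether a position is a key. The second is to find that key's number in a numbering of the keys fixed by the code.

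**Lemma 9.** *Let $X_k\ne\emptyset$ be the family of tame $k$-element subsets of a cell. It has a searchable code of range at most $(1+A/T)|X_k|$. Encoding takes time $O(1+k+D)$.*

*Proof.* The cases $k\le1$ are trivial. Otherwise $k\le2L$ and $D\le2L^2$.

**Shapes.** List the crowded prefixes by length, and lexicographically within each length. For each of them, record how many keys extend each of its two children, capped at $2$. This gives a word of length at most $L$, the *shape*, over the six pairs in $\{0,1,2\}^2$ with sum at least $2$.

The shape determines the stems. Number the keys in the order in which their stems appear. The set is determined by its shape and by the $kt-D$ bits that follow the stems, and all values of these bits can occur. If $a(k,D)$ is the number of shapes with parameters $k$ and $D$, then
$$|X_k|=\sum_Da(k,D)\,2^{kt-D}.\tag{7}$$

**Ranking shapes.** Shapes are recognized by a deterministic automaton with $\log^{O(1)}n$ states. A state records

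- the number of letters read and the current depth,
- the numbers of pending crowded prefixes at this depth and the next,
- the number and total length of the stems found so far.

The automaton rejects if a crowded prefix has length $t$ or the word has more than $L$ letters. It accepts if the word ends exactly when nothing is pending.

Cut a shape into $O(1/\delta)$ *chunks* of $b=\lfloor\frac\delta3\log n\rfloor$ letters, the last possibly shorter. There are $O(n^\delta)$ possible chunks. For each $k$, $D$ and state, tabulate the number of accepted completions that begin with each chunk, together with the prefix sums of these numbers. They are all at most $6^{L+1}=n^{O(1)}$.

The rank of a shape in $[a(k,D)]$ is then a sum of $O(1)$ table entries. Conversely, $O(1)$ predecessor searches recover the chunks from the rank.

For fixed $D$, the codeword is the rank followed by the $kt-D$ remaining bits, ordered by key. Lemma 3(a) unites the different values of $D$, and (7) gives the bound on the range. The shape is computed by splitting the keys level by level, in time $O(k+D)$.

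**Searching.** To look up $y\in\{0,1\}^t$, recover $D$ and the chunks. Extend the state by the depth and the position within its level of the longest prefix of $y$ known to be crowded. When the letter of that prefix is read, the next bit of $y$ selects one of its two entries.

- If the entry is $0$, then $y$ is not a key.
- If it is $2$, we continue with the child.
- If it is $1$, we have found a stem. We note its number, its length and the total length of all earlier stems.

A chunk consumes at most $b$ bits of $y$. It can therefore be processed by one lookup in a table indexed by the extended state, the chunk and the next $b$ bits of $y$. The noted quantities locate the remaining bits of the only key that can equal $y$, and one read completes the comparison. ∎

**Lemma 10.** *Let $s\le\min(2B,u)$. The buckets with $s$ keys and only tame cells, together with their values, can be encoded in the range*
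$$N_s=\Big\lfloor(1+\eta)\tbinom us\sigma^s\Big\rfloor.$$
*Given $s$ and tables, a dictionary query takes constant time and $O(1)$ reads. Encoding takes time $O(B+\sum D)$, where the sum is over the cells of the bucket.*

*Proof.* For $0\le j\le20$ and $k\le2B$, let $X_{j,k}$ be the family of $k$-element subsets of $F^j$ consecutive cells in which all cells are tame. For $j\ge1$,
$$X_{j,k}=\bigsqcup_{k_1+\dots+k_F=k}\ \prod_{i=1}^FX_{j-1,k_i}.$$
The union has at most $(2B+1)^F=n^{o(1)}$ terms, and we drop the empty ones. Starting from Lemma 9, apply Lemma 3(b) to each product and Lemma 3(a) to the union.

By induction, the range is at most $(1+4A/T)^{e_j}|X_{j,k}|$, where $e_0=1$ and $e_j=Fe_{j-1}+2=O(F^j)$. Finally, apply Lemma 3(b) to the codeword for $X_{20,s}$ and the $s$ values, listed in the order of their keys. Since $|X_{20,s}|\le\binom us$ and $(1+4A/T)^{O(B)}\le1+\eta$, the range is at most $N_s$.

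A query descends through the 20 levels. On each level it recovers $(k_1,\dots,k_F)$ and looks up the number of keys to the left of the relevant child. Together with Lemma 9, this decides membership and gives the number of the key, and hence its value.

During encoding, each level has $O(B)$ components with $O(B)$ words in total. A count vector is turned into its index in time $O(F)$ by packing it into a word and using a table. This gives the time bound. ∎

### 8.3 Proof of Theorem 2

Draw permutations $\pi$ from Lemma 8 until $\pi(S)$ is well spread. This takes at most two attempts in expectation. Let $s_i$ be the load of bucket $i$ and let $z_i\in[N_{s_i}]$ be its codeword from Lemma 10. By (W3), computing all codewords takes time $O(n)$.

We store the records $(s_i,z_i)$ using Theorem 6. A query computes $\pi(x)$, obtains the load of its bucket and runs the query of Lemma 10. This takes constant time in the worst case.

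**Hypotheses of Theorem 6.** The types are the integers $s\le u$ with $|s-\mu|\le\Delta$, so we take $\tau=2\lceil\Delta\rceil+1$. Let $p_s$ be the distribution $\mathrm{Bin}(u,\theta)$ conditioned on this set. It is proportional to $\binom us(\theta/(1-\theta))^s$, so it has a description of $w^{O(1)}$ bits. Also,
$$p_s\ge\tbinom us\theta^s(1-\theta)^{u-s}.\tag{8}$$

Passing from one type $s$ to the next multiplies $\binom us\sigma^s$ by $\sigma(u-s)/(s+1)=2^{\pm O(w)}$. Hence all values $\log N_s$ lie within $O(\tau w)$ of their minimum $\ell$.

We have $(u/s)^s\le\binom us\le(eu/s)^s$ and $u/s=(1\pm o(1))U/n$. As $\lambda\ge1$, this gives $\ell=\Theta(B\lambda)$. From $\lambda\le w\le\lambda+\log n+1$ we obtain
$$\Omega(\log^9n)\le\ell/w\le O(B).$$
Since $\tau\log n=O(\log^7n)$, all hypotheses hold.

**Construction time.** Theorem 6 takes time
$$O\big(mB+\tau m\log^3n+\tau w\big)=O\big(n+n/\log n+w\log^6n\big).$$
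Choose $\delta$ so that all factors $n^{O(\delta)}$ are $O(n^{\min(\varepsilon,1/2)})$. Then the tables and $\pi$ occupy $O(wn^\varepsilon)$ bits. They are computed in expected time $\sqrt n\,w^{O(1)}=O(n+w^{O(1)})$.

**Space.** By (8), $\sum_is_i=n$ and $mu=U'$,
$$\sum_i\log\frac{N_{s_i}}{p_{s_i}}\le n\log\sigma+\log\frac1{\theta^n(1-\theta)^{U'-n}}+1.$$
Since $n$ is the mode of $\mathrm{Bin}(U',\theta)$, we have $\binom{U'}n\theta^n(1-\theta)^{U'-n}\ge1/(U'+1)$. The sum is therefore at most $n\log\sigma+\log\binom{U'}n+O(w)$.

It remains to bound the cost of padding the universe, which is
$$\log\binom{U'}n-\log\binom Un=\sum_{j=U+1}^{U'}\log\frac j{j-n}.$$
If $U\ge2n$, there are at most $u\le BU/n$ terms of size $O(n/U)$. If $U<2n$, then $Y=1$ and there are at most $B$ terms of size $O(\log n)$. In both cases the cost is $O(B\log n)$ bits.

Adding the $O(\tau w\log n)$ bits from Theorem 6 gives $\mathrm{OPT}+O(w\log^{10}n)$ bits. ∎

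## 9 Conclusion and Future Work

A static dictionary can be stored within $O(n^\varepsilon)$ words of the information-theoretic bound while keeping the constant query time and linear construction time of the classical scheme of Fredman, Komlós and Szemerédi [7]. The argument of Section 5 is not specific to the Fourier transform. It makes the outputs of any linear circuit locally accessible at the price of one catalyst cell per gate, provided a query can compute the wiring and coefficients.

Three questions remain open.

1. Can one-bit retrieval with polylogarithmic redundancy and constant query time be built in linear time? Dietzfelbinger and Walzer [4] achieve the space and query bounds with a slower construction. Our solver does not apply, because it needs a field with at least as many elements as there are keys.
2. Can the $n^\varepsilon$ words for tables and hashing be avoided while keeping linear construction time?
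3. Can the hiding of data in gates be made practical, perhaps with a smaller circuit than the butterfly?

## References

1. Y. Arbitman, M. Naor, G. Segev. Backyard cuckoo hashing: Constant worst-case operations with a succinct representation. *FOCS*, 2010.
2. A. Brodnik, J. I. Munro. Membership in constant time and almost-minimum space. *SIAM J. Comput.* 28(5), 1999.
3. M. Dietzfelbinger, R. Pagh. Succinct data structures for retrieval and approximate membership. *ICALP*, 2008.
4. M. Dietzfelbinger, S. Walzer. Constant-time retrieval with $O(\log m)$ extra bits. *STACS*, 2019.
5. P. C. Dillinger, L. Hübschle-Schneider, P. Sanders, S. Walzer. Fast succinct retrieval and approximate membership using ribbon. arXiv:2109.01892, 2021.
6. Y. Dodis, M. Pătraşcu, M. Thorup. Changing base without losing space. *STOC*, 2010.
7. M. L. Fredman, J. Komlós, E. Szemerédi. Storing a sparse table with $O(1)$ worst case access time. *J. ACM* 31(3), 1984.
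8. P. X. Gallagher. Primes in progressions to prime-power modulus. *Invent. Math.* 16, 1972.
9. J. von zur Gathen, J. Gerhard. *Modern Computer Algebra*. 3rd edition, Cambridge University Press, 2013.
10. T. Hagerup, T. Tholey. Efficient minimal perfect hashing in nearly minimal space. *STACS*, 2001.
11. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58, 1963.
12. Y. Hu, W. Kuszmaul, J. Liang, H. Yu, J. Zhang, R. Zhou. Static retrieval revisited: To optimality and beyond. arXiv:2510.18237, 2025.
13. Y. Hu, J. Liang, H. Yu, J. Zhang, R. Zhou. Optimal static dictionary with worst-case constant query time. *STOC*, 2025. arXiv:2412.10655.
14. H. Iwaniec. On zeros of Dirichlet's $L$ series. *Invent. Math.* 23, 1974.
15. E. Kaplan, M. Naor, O. Reingold. Derandomized constructions of $k$-wise (almost) independent permutations. *Algorithmica* 55(1), 2009.
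16. M. Luby, C. Rackoff. How to construct pseudorandom permutations from pseudorandom functions. *SIAM J. Comput.* 17(2), 1988.
17. R. Pagh. Low redundancy in static dictionaries with constant query time. *SIAM J. Comput.* 31(2), 2001.
18. M. Pătraşcu. Succincter. *FOCS*, 2008.
19. M. Pătraşcu, E. Viola. Cell-probe lower bounds for succinct partial sums. *SODA*, 2010.
20. E. Porat. An optimal Bloom filter replacement based on matrix solving. *CSR*, 2009.
21. J. Thorner, A. Zaman. Refinements to the prime number theorem for arithmetic progressions. arXiv:2108.10878, 2021.
22. H. Yu. Nearly optimal static Las Vegas succinct dictionary. *STOC*, 2020; *SIAM J. Comput.* 51(3), 2022.
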